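\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}

\title{Counterexamples in the structure theory of\\ totally disconnected locally compact groups:\\ amenability, rank and abstract simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compactly generated, amenable, totally disconnected locally compact group that is not elementary in the sense of Wesolek. It has no non-discrete, compactly generated, topologically simple subquotient. We show that every countable successor ordinal is the decomposition rank of an elementary group, and that the rank is unbounded even among topologically simple elementary groups. We also construct a compactly generated, topologically simple locally compact group that is not abstractly simple. These results answer six questions from the problem list of Caprace and Monod.
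\end{abstract}

\section{Introduction}

The structure theory of totally disconnected, locally compact, second countable (t.d.l.c.s.c.) groups is organized around two classes. One is Wesolek's class $\sE$ of \emph{elementary} groups \cite{W}, which are built from profinite and discrete groups by extensions and countable increasing unions of open subgroups. The complexity of $G\in\sE$ is measured by a countable successor ordinal, the \emph{decomposition rank} $\xi(G)$. The other is the class $\sS$ of non-discrete, compactly generated, topologically simple groups.

A group with a subquotient in $\sS$ is not elementary, and no other obstruction was known. Reid \cite[\S3.3]{R} formulated a statement about contraction groups which would imply that there is no other obstruction, that $\xi$ has a countable upper bound, and that $\sE$ is a Borel class. A construction of Caprace and Wesolek \cite{CW} refuted that statement but left its three consequences open; see \cite[\S1]{Si}. We show that all three are false. Problem numbers below refer to the arXiv version of \cite{CM}.

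\begin{mainthm}\label{A}
There is a compactly generated amenable t.d.l.c.s.c.\ group that is not elementary and has no subquotient in $\sS$.
\end{mainthm}

This answers negatively Wesolek's question whether amenable groups are elementary (Problem~9.6), and the question whether every non-elementary group has a subquotient in $\sS$ (Problem~9.2).

\begin{mainthm}\label{B}
Every countable successor ordinal is the decomposition rank of an amenable elementary group.
\end{mainthm}

This answers Problem~9.1. Reid and Wesolek \cite{RW} constructed groups of rank $\omega+2$. The largest rank previously attained, to our knowledge, is $\omega^\omega+1$, by Silva \cite{Si}. As explained in \cite[\S3.3]{R}, Theorem~\ref{B} implies that the elementary groups do not form a Borel set of closed subgroups of $\Sym(\mathbb N)$.

\begin{mainthm}\label{C}
There are amenable, topologically simple, elementary groups of arbitrarily large countable rank. There is also an amenable, topologically simple t.d.l.c.s.c.\ group that is not elementary.
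\end{mainthm}

Problem~9.3 asks whether all topologically simple elementary groups have rank~$2$, as the examples recorded there do.

Our last theorem concerns the problem that motivated the Tits core of \cite{CRW1,R}: is every group in $\sS$ simple as an abstract group?

\begin{mainthm}\label{D}
There is a group $G\in\sS$ with a dense normal subgroup $L$ such that $G/L$ is uncountable and abelian. With a finer topology, $L$ also belongs to $\sS$, and $\Inn(L)$ is not closed in $\Aut(L)$.
\end{mainthm}

This answers Problems~5.3 and~5.4; the former is also \cite[Question~40]{N} and one of the key problems of \cite{CRW2}. Willis \cite{Wi} gave topologically simple groups that are not abstractly simple, but they are not compactly generated. Within $\sS$ only positive results and criteria were known; see \cite{CRW1,CRW2,GR,N}.

We do not decide whether a group in $\sS$ can be amenable (Problem~5.8), or whether all its contraction groups can be trivial \cite[Question~1]{R}.

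\paragraph{Methods.}
The difficulty in iterating wreath products transfinitely is to regain compact generation after a limit stage. We arrange that only one generator fails to normalize a given compact open subgroup. The other generators can then be packed into two, by the method of B.~H.~and H.~Neumann \cite{NN}, without losing local compactness. The basic step is a variant of the construction in \cite[\S9]{RW}, and we work inside P.~Hall's wreath powers \cite{H}. Iterating the step upwards gives Theorem~\ref{B}. Iterating it infinitely often downwards gives Theorem~\ref{A}; amenability comes from approximation by amenable marked groups, an idea going back to Grigorchuk \cite{G}.

Theorem~\ref{D} is proved in \S\ref{sec:D}, which depends only on \S\ref{sec:prelim}. It uses a group of piecewise tree automorphisms, related to those in \cite{GR}, on a tree of infinite valency, as in \cite{Sm}.

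\section{Preliminaries}\label{sec:prelim}

All locally compact groups below are t.d.l.c.s.c. A continuous surjective homomorphism between such groups is open. A \emph{subquotient} is a Hausdorff quotient of a closed subgroup. We write $\Res(G)$ for the intersection of the open normal subgroups of $G$, and $[x,y]=xyx\inv y\inv$. We use the following results of Wesolek \cite[Theorem~1.3, \S4, Proposition~6.3]{W}.

\begin{itemize}
\item[(E1)] The class $\sE$ is closed under extensions, Hausdorff quotients and countable increasing unions of open subgroups. If $H\to G$ is a continuous injective homomorphism and $G\in\sE$, then $H\in\sE$.
\item[(E2)] The trivial group has rank $1$. If $1\ne G\in\sE$ is the increasing union of compactly generated open subgroups $O_i$, then $\xi(G)=(\sup_i\xi(\Res(O_i)))+1$. In particular $\xi(G)=\xi(\Res(G))+1$ if $G$ is compactly generated. The rank does not increase on passing to a subquotient.
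\item[(E3)] No group in $\sS$ is elementary.
\end{itemize}

Amenability passes to subquotients, extensions and increasing unions of open subgroups. A locally compact group is amenable if it has a dense subgroup that is amenable as a discrete group, or a closed amenable subgroup of finite covolume.

Let $X$ be a countable set, and give $\Sym(X)$ the topology of pointwise convergence. A \emph{pair} $(G,U)$ on $X$ consists of a compact subgroup $U\le\Sym(X)$ and a group $G$ generated by $U$ and countably many permutations that commensurate $U$. Then $[G:U]$ is countable, and $G$ has a unique group topology in which $U$, with its given topology, is open. We always use this topology, which is t.d.l.c.s.c. To show that $g$ commensurates $U$, it suffices to show that each of $g^{\pm1}$ conjugates an open subgroup of $U$ into $U$.

For $G\le\Sym(X)$ and $B\subseteq X$, let $G(B)$ be the subgroup of elements supported in $B$. We recall Higman's double commutator lemma.

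\begin{lem}\label{higman}
If $N\trianglelefteq G\le \Sym(X)$ and $gB\cap B=\emptyset$ for some $g\in N$, then $[G(B),G(B)]\le N$.
\end{lem}
\begin{proof}
For $k,l\in G(B)$, the element $gk\inv g\inv$ commutes with $k$ and $l$. Hence $[k,l]=[[k,g],l]\in N$.
\end{proof}

\section{The basic step}\label{sec:step}

Let $X$ be a countable set with a base point $0$ and at least two elements. Let $\hat X$ be the set of sequences $x=(x_n)_{n\in\Z}$ in $X$ with $x_n=0$ for all but finitely many $n$. Its base point is the zero sequence. A \emph{vertex of level $n$} is a pair
\[
v_n(x)=\big(n,(x_k)_{k>n}\big),\qquad x\in\hat X .
\]
Put $o_n=v_n(0)$.

Take an integer $h$ and a family of permutations $g|_v\in\Sym(X)$, indexed by the vertices, all but finitely many of which fix $0$. The formula
\[
(gx)_{n+h}=g|_{v_n(x)}(x_n)
\]
defines a permutation $g$ of $\hat X$; the equation $gx=y$ is solved from the top coordinate downwards. We call the $g|_v$ the \emph{sections} of $g$. These permutations form a group $W$, and $g\mapsto h=h(g)$ is a homomorphism. The group $W$ acts on vertices by $gv_n(x)=v_{n+h(g)}(gx)$, and
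\begin{equation}\label{cocycle}
(gk)|_v=g|_{kv}\,k|_v,\qquad (gkg\inv)|_{gv}=g|_{kv}\,k|_v\,(g|_v)\inv .
\end{equation}

Let $W_n$ consist of the elements of $\ker h$ whose sections at levels greater than $n$ are trivial. These are the elements that change no coordinate above $n$. We have $gW_ng\inv=W_{n+h(g)}$. The group $W_n$ fixes every vertex of level $n$, and taking sections at that level is a homomorphism on $W_n$ with kernel $W_{n-1}$.

The \emph{shift} $a\in W$ has $h(a)=1$ and trivial sections. For $g\in\Sym(X)$, let $g[v]\in\ker h$ have section $g$ at $v$ and trivial sections elsewhere. Write $g[n]=g[o_n]$, so that $ag[n]a\inv=g[n+1]$.

Now let $(G,U)$ be a pair on $X$ such that $U$ fixes $0$. Put
\begin{align*}
\hat U&=\{g\in\ker h: g|_v\in U\text{ for all }v\},\\
\hat G&=\{g\in W: g|_v\in G\text{ for all }v,\text{ and }g|_v\in U\text{ for all but finitely many }v\}.
\end{align*}
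Taking sections identifies $\hat U$ homeomorphically with a power of $U$, so $\hat U$ is compact. It fixes $0$ and every $o_n$. The group $\hat G$ is generated by $\hat U$, $a$ and the elements $g[v]$ with $g\in G$. The shift normalizes $\hat U$, and by \eqref{cocycle}, $g[v]$ conjugates the open subgroup
\[
\{u\in\hat U: uv=v,\ u|_v\in g\inv Ug\}
\]
into $\hat U$. So $(\hat G,\hat U)$ is a pair. The stabilizer of a vertex $v$ is open, and $g\mapsto g|_v$ is a continuous homomorphism from it to $G$.

The group $\hat G^0=\hat G\cap\ker h$ is the increasing union of the open subgroups
\[
O_r=\{g\in\hat G^0: g|_v\in U\text{ whenever the level of $v$ is not in }[-r,r]\}.
\]
From the definitions,
\begin{equation}\label{Or}
O_r=\hat U\,(O_r\cap W_r),\qquad O_r\cap W_{-r-1}\le\hat U .
\end{equation}

\begin{lem}\label{stack}
If $G$ is elementary, respectively amenable, then so is $\hat G^0$.
\end{lem}
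\begin{proof}
For $|n|\le r$, the group $(O_r\cap W_n)/(O_r\cap W_{n-1})$ is the restricted product of countably many copies of $G$ with respect to $U$. This is an increasing union of open subgroups of the form $G^k\times U^{\mathbb N}$. By \eqref{Or}, the groups $O_r/(O_r\cap W_r)$ and $O_r\cap W_{-r-1}$ are compact. So each $O_r$ has the required property, and hence so does $\hat G^0$.
\end{proof}

Write $\mathcal N(U)$ for the group of permutations of $X$ that fix $0$ and normalize $U$. Given $J\subseteq\Z$ and $d_j\in\mathcal N(U)$ for $j\in J$, let $\prod_{j\in J}d_j[j]\in\ker h$ have section $d_j$ at $o_j$ and trivial sections elsewhere. Since $\hat U$ fixes each $o_j$, \eqref{cocycle} shows that this element lies in $\mathcal N(\hat U)$, even when $J$ is infinite.

\begin{prop}\label{step}
Let $(G,U)$ be a pair such that $U$ fixes $0$. Suppose that $G=\langle U,t,d_j\ (j\in J)\rangle$, where $d_j\in\mathcal N(U)$, the point $t(0)$ is not fixed by $U$, and $J\subseteq\Z$ contains no two consecutive integers. Put
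\[
b=\prod_{j\in J}d_j[j],\qquad G^+=\langle\hat U,\ t[0],\ a,\ b\rangle .
\]
\begin{itemize}
\item[(i)] The group $G^+$ is compactly generated, and $G$ is a subquotient of $\Res(G^+)$. In particular, if $G^+$ is elementary then so is $G$, and $\xi(G^+)>\xi(G)$.
\item[(ii)] If $J=\{2,4,8,\dots\}$ and $G$ is elementary, respectively amenable, then so is $\langle\hat G,b\rangle$.
\end{itemize}
\end{prop}
\begin{proof}
Both groups form pairs with $\hat U$, and all sections of their elements lie in $G$.

(i) Compact generation is clear. Let $R=\Res(G^+)$. For $u\in U$ and any vertex $v$ we have $a^nu[v]a^{-n}=u[a^nv]\to1$ as $n\to\infty$, so $u[v]\in R$. These elements generate a dense subgroup of $\hat U$, so $\hat U\le R$.

Choose $\sigma\in U$ moving $t(0)$. Then $\rho=(t\inv\sigma t)[1]$ lies in $R$, and $w=\rho o_0$ differs from $o_0$ in coordinate $1$ only. Let $k$ be $t[0]$ or $a^{-j}ba^j$ with $j\in J$, so that $k|_{o_0}$ is $t$ or $d_j$. Since $j+1\notin J$, we have $k|_{o_1}=1$. Hence $k$ fixes both $o_0$ and $w$; also $k|_w=1$. By \eqref{cocycle}, the element $k\rho\inv k\inv\rho\in R$ fixes $o_0$ and has section $k|_{o_0}$ there. So the continuous homomorphism $g\mapsto g|_{o_0}$ maps the stabilizer of $o_0$ in $R$ onto $G$. The last assertion follows from (E1) and (E2).

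(ii) An element $g\in\hat G^0$ fixes $o_n$ for all large $n$, and $J$ is bounded below. So $b|_{gv}=b|_v$ for all but finitely many $v$, and \eqref{cocycle} gives $bgb\inv\in\hat G^0$. The same holds for $b\inv$. Thus $\hat G^0$ is an open normal subgroup of $\langle\hat G,b\rangle$, and the quotient is generated by $a$ and $b$. For $n\ne0$ the set $J\cap(J+n)$ is finite, so $[b,a^nba^{-n}]\in\hat G^0$. The quotient is therefore discrete and metabelian. Now apply Lemma~\ref{stack}.
\end{proof}

\section{Groups of every rank}\label{sec:rank}

Let $\Lambda$ be a countable linearly ordered set. Let $X(\Lambda)$ be the set of finitely supported functions $\Lambda\to\F_3$, with base point the zero function. Let $U_\Lambda$ be the group of permutations $u$ of $X(\Lambda)$ of the form
\[
(ux)_\lambda=\epsilon(\lambda,x|_{>\lambda})\,x_\lambda ,
\]
where $\epsilon$ is an arbitrary function with values $\pm1$. This group preserves supports. It is compact, being a continuous image of the space of functions $\epsilon$.

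Suppose that $\Lambda$ is a non-empty convex subset of $\Lambda'$. Let $B_\Lambda\subseteq X(\Lambda')$ be the set of functions that vanish at all positions above $\Lambda$. We embed $\Sym(X(\Lambda))$ in $\Sym(X(\Lambda'))$ by letting it act on the $\Lambda$-coordinates of the points of $B_\Lambda$ and fix all other points. These embeddings are compatible with composition of inclusions.

\begin{lem}\label{extend}
We have $U_{\Lambda'}=C\rtimes U_\Lambda$, where $C$ is the closed subgroup of elements that do not change the $\Lambda$-coordinates of any point of $B_\Lambda$. The group $\Sym(X(\Lambda))$ normalizes $C$ and meets it trivially. Consequently $\mathcal N(U_\Lambda)\le\mathcal N(U_{\Lambda'})$, and each pair $(G,U_\Lambda)$ gives a pair $(C\rtimes G,U_{\Lambda'})$.
\end{lem}
\begin{proof}
The action of $U_{\Lambda'}$ on the $\Lambda$-coordinates of points of $B_\Lambda$ is a retraction onto $U_\Lambda$ with kernel $C$. Write $B_\Lambda=X(\Lambda)\times X(\Lambda^-)$, where $\Lambda^-$ is the part of $\Lambda'$ below $\Lambda$. Then $C$ is the direct product of the subgroup of $U_{\Lambda'}$ supported outside $B_\Lambda$ and the group $\prod_{X(\Lambda)}U_{\Lambda^-}$, acting fibrewise on $B_\Lambda$. The group $\Sym(X(\Lambda))$ centralizes the first factor and permutes the coordinates of the second. The remaining assertions follow.
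\end{proof}

For $\lambda\in\Lambda$, let $t_\lambda\in\Sym(X(\Lambda))$ be the image of the permutation $x\mapsto x+1$ of $X(\{\lambda\})=\F_3$. By Lemma~\ref{extend}, $t_\lambda$ commensurates $U_\Lambda$, and
\begin{equation}\label{compact}
\langle U_\Lambda,t_\lambda\rangle=C\rtimes\Sym(\F_3)=U_\Lambda\langle t_\lambda\rangle\quad\text{is compact.}
\end{equation}
The point $t_\lambda(0)$ is not fixed by $U_\Lambda$.

Order $\Z\times\Lambda$ lexicographically. Then
\[
X(\Z\times\Lambda)=\widehat{X(\Lambda)},\qquad U_{\Z\times\Lambda}=\widehat{U_\Lambda},
\]
and the embedding associated with the convex subset $\{n\}\times\Lambda$ is $g\mapsto g[n]$.

\paragraph{The tower.}
Start with a countable ordered set $\Lambda_0$, an element $t=t_\lambda$ with $\lambda\in\Lambda_0$, and a countable group $D_0\le\mathcal N(U_{\Lambda_0})$. For countable ordinals $\alpha$ we define countable ordered sets $\Lambda_\alpha$, each convex in all later ones, and an increasing chain of countable groups $D_\alpha\le\mathcal N(U_{\Lambda_\alpha})$.

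At a limit ordinal, take unions; this is permitted by Lemma~\ref{extend}. At a successor, put $\Lambda_{\alpha+1}=\Z\times\Lambda_\alpha$ and identify $\Lambda_\alpha$ with $\{0\}\times\Lambda_\alpha$. List $D_\alpha$ as $d_2,d_4,d_8,\dots$, allowing repetitions, and put $b=\prod_jd_j[j]$ and $D_{\alpha+1}=\langle D_\alpha,a,b\rangle$. Finally, define
\[
G_\alpha=\langle U_{\Lambda_\alpha},\ t,\ D_\alpha\rangle .
\]
By Lemma~\ref{extend}, $G_\beta$ is a closed subgroup of $G_\alpha$ for $\beta<\alpha$.

\begin{prop}\label{tower}
If $G_0$ is amenable, then so is every $G_\alpha$. If $G_0$ is elementary, then so is every $G_\alpha$, and $\xi(G_\alpha)>\alpha$.
\end{prop}
\begin{proof}
We use induction on $\alpha$. At a successor there are inclusions of open subgroups $G_\alpha^+\le G_{\alpha+1}\le\langle\hat G_\alpha,b\rangle$, and Proposition~\ref{step} applies. At a limit, $G_\alpha$ is the increasing union of the open subgroups $\langle U_{\Lambda_\alpha},G_\beta\rangle$ for $\beta<\alpha$. Each is an extension of $G_\beta$ with compact kernel, by Lemma~\ref{extend}. In the elementary case $\xi(G_\alpha)\ge\xi(G_\beta)>\beta$ for all $\beta<\alpha$, and $\xi(G_\alpha)$ is a successor ordinal, so $\xi(G_\alpha)>\alpha$.
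\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\Lambda_0$ to be a point and $D_0=1$, so that $G_0=\Sym(\F_3)$. Let $\alpha\ge1$. Among the closed subgroups of $G_\alpha$ of rank greater than $\alpha$, choose $H$ of least rank. It is amenable. If $O\le H$ is compactly generated and open, then $\xi(\Res(O))<\xi(H)$, so $\xi(\Res(O))\le\alpha$. By (E2), $\xi(H)=\alpha+1$.
\end{proof}

\section{An amenable non-elementary group}\label{sec:K}

Let $\Lambda$ be the set of finitely supported integer sequences $(n_0,n_1,\dots)$, ordered lexicographically, and let $\mathbf 0$ be the zero sequence. Put $X=X(\Lambda)$, $U=U_\Lambda$ and $t=t_{\mathbf 0}$. Splitting off the first entry identifies $\Lambda$ with $\Z\times\Lambda$, so
\[
X=\hat X,\qquad U=\hat U,\qquad t=t[0].
\]
In particular the shift $a$ lies in $\mathcal N(U)$, and $e(g)=g[0]$ defines an endomorphism of $\Sym(X)$ that preserves $\mathcal N(U)$. The \emph{leading position} of a non-zero $x\in X$ is the largest element of its support.

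Fix a sequence $m=(m_0,m_1,\dots)$ of integers $m_i\ge2$, and put
\[
b_i=\prod_{r\ge0}e^r\big(a[m_{i+r}]\big)\qquad(i\ge0).
\]
The $r$th factor moves only points whose leading position begins with $r$ zeros followed by $m_{i+r}$. So the factors have disjoint supports, and the product converges in the closed subgroup $\mathcal N(U)$ of $\Sym(X)$. These leading positions are all greater than $\mathbf 0$, whereas $t$ moves only points that vanish above $\mathbf 0$. Therefore
\begin{equation}\label{recursion}
b_i=b_{i+1}[0]\;a[m_i],\qquad [b_i,t]=1 .
\end{equation}
Define compactly generated groups
\[
K_i=\langle U,t,a,b_i\rangle,\qquad K=K_0 .
\]
By \eqref{recursion}, $K_i$ is the group $K_{i+1}^+$ of Proposition~\ref{step}, with $J=\{0,m_i\}$. It is an open subgroup of $\hat K_{i+1}$.

\begin{prop}\label{nonelem}
For every $m$, the group $K$ is not elementary.
\end{prop}
\begin{proof}
Otherwise Proposition~\ref{step}(i) gives $\xi(K_0)>\xi(K_1)>\xi(K_2)>\cdots$.
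\end{proof}

Let $\Gamma=\langle t,a,b_0\rangle$, regarded as a discrete group. Call $m$ \emph{$\varepsilon$-good} if $\Gamma$ has a finite subset $F$ with $|sF\setminus F|<\varepsilon|F|$ for each $s\in\{t,a,b_0\}$.

\begin{lem}\label{good}
Given $m_0,\dots,m_{n-1}$ and $\varepsilon>0$, there is an integer $\ell$ such that every sequence $m$ with these initial terms and with $m_n\ge\ell$ is $\varepsilon$-good.
\end{lem}
\begin{proof}
Suppose not. Then there are sequences $m^{(k)}$ with the given initial terms, none of them $\varepsilon$-good, such that $m_n^{(k)}\to\infty$. Fix a non-principal ultrafilter on the indices $k$, and denote ultrapowers by a star. Let $b_i^*\in\Sym(X)^*$ be represented by the elements $b_i$ associated with the sequences $m^{(k)}$, and put $\Gamma_i^*=\langle t,a,b_i^*\rangle$.

The group $\Gamma_i^*$ lies in $W^*$. So it acts on the ultrapower of the vertex set, with levels in the ordered group $\Z^*$, and its elements have sections in $\Sym(X)^*$. By \L o\'s's theorem, \eqref{cocycle} still holds. So do the following two facts about $g\in\ker h$: if its sections above level $j$ are trivial then it fixes all vertices of level $j$, and if all its sections are trivial then $g=1$. Each generator of $\Gamma_i^*$ has at most two non-trivial sections, so every element has only finitely many. Also $h(\Gamma_i^*)=\Z$.

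\smallskip
\emph{Claim. Suppose that for each $j\in\Z^*$ there is an amenable group $A_j$ containing all sections at level $j$ of all elements of $\Gamma_i^*$. Then $\Gamma_i^*$ is amenable.}
\smallskip

It suffices to treat a finitely generated subgroup $\Delta\le\Gamma_i^*\cap\ker h$. As $\Delta$ preserves levels, its non-trivial sections occur at finitely many levels $j_1>\dots>j_r$. Let $\Delta_p$ be the subgroup of elements with trivial sections at levels $j_1,\dots,j_p$. Then $\Delta_0=\Delta$ and $\Delta_r=1$. Taking sections at level $j_p$ is a homomorphism from $\Delta_{p-1}$ to a direct sum of copies of $A_{j_p}$, with kernel $\Delta_p$. This proves the claim.

Consider first $i=n$. The element of $\Z^*$ represented by $(m_n^{(k)})_k$ is not in $\Z$, and $\Gamma_n^*$ changes levels only by elements of $\Z$. By \eqref{cocycle} and \eqref{recursion}, we may take $A_j=\langle t,b_{n+1}^*\rangle$ for $j\in\Z$, and $A_j=\langle a\rangle$ for $j\notin\Z$. These groups are abelian, so $\Gamma_n^*$ is amenable. For $i<n$ we may take $A_j=\Gamma_{i+1}^*$. By downward induction, $\Gamma_0^*$ is amenable.

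Choose a finite set $F\subseteq\Gamma_0^*$ with $|sF\setminus F|<\varepsilon|F|$ for the three generators $s$, and represent its elements by words. These conditions are guaranteed by finitely many equations and inequations between words. They therefore hold for some $m^{(k)}$, which is a contradiction.
\end{proof}

\begin{prop}\label{amenable}
If $m$ grows sufficiently fast, then $K$ is amenable.
\end{prop}
\begin{proof}
Choose $m_n$ recursively, using Lemma~\ref{good} with $\varepsilon=1/(n+1)$. Then $\Gamma$ satisfies F\o lner's condition, so its closure $\overline\Gamma$ in $K$ is amenable. The elements $a$ and $b_0$ normalize $U$, and $U\langle t\rangle=\langle t\rangle U$ by \eqref{compact}. Hence $K=U\Gamma$, and $\overline\Gamma$ is cocompact.

Both $K$ and $\overline\Gamma$ are topologically generated by elements that normalize a compact open subgroup, so both are unimodular. Thus the compact space $K/\overline\Gamma$ carries a non-zero finite invariant measure, and $K$ is amenable.
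\end{proof}

\section{Absence of simple subquotients}

In the next two lemmas, $H$ is a t.d.l.c.s.c.\ group and $\pi:H\to S$ is a continuous surjective homomorphism with $S\in\sS$. Call an open subgroup of $H$ \emph{full} if it maps onto $S$. Every full subgroup contains a compactly generated full subgroup. An open subgroup of a full subgroup is again full if it is normal or has finite index. Call a subgroup $N\le H$ \emph{essential} if $\pi(N)\ne1$.

\begin{lem}\label{essential}
Let $N$ be an essential closed normal subgroup of a full subgroup $H'$.
\begin{itemize}
\item[(a)] If $N_1$ is a closed normal subgroup of $N$ and $N/N_1$ is elementary, then $N_1$ is essential. In particular $N$ is not elementary, and every open subgroup of $N$ is essential.
\item[(b)] If $N'$ is an essential normal subgroup of $H'$, then $N\cap N'$ is essential.
\end{itemize}
\end{lem}
\begin{proof}
The group $\pi(N)$ is non-trivial and normal in $S$, hence dense.

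(a) Put $N_0=N\cap\ker\pi$. All three assertions follow once we know that $N/N_0$ is not elementary. Suppose it is, and let $V\le H'$ be compact and open. Then $NV/N_0$ is elementary and maps onto $S$, contrary to (E1) and (E3).

(b) Otherwise the dense subgroups $\pi(N)$ and $\pi(N')$ commute, and $S$ is abelian. This is impossible, since $S$ has proper open subgroups.
\end{proof}

\begin{lem}\label{descent}
Let $(G,U)$ be a pair such that $U$ fixes $0$, and let $\phi:H\to\hat G$ be a continuous homomorphism with inessential kernel. Then there is a vertex $v$ with finite $H$-orbit such that the homomorphism $g\mapsto\phi(g)|_v$, from the stabilizer $H_v$ to $G$, has inessential kernel.
\end{lem}
\begin{proof}
After dividing by $\ker\phi$, we regard $H$ as a subgroup of $\hat G$, with a possibly finer topology.

\emph{Finding the level.} The subgroup $H^0=H\cap\ker h$ is full, and the groups $M_n=H\cap W_n$ form an increasing chain of closed normal subgroups of $H^0$. Choose a compactly generated full subgroup $H'\le H^0$. It lies in some $O_r$. By \eqref{Or}, both $H'/(H'\cap M_r)$ and $H'\cap M_{-r-1}$ inject continuously into compact groups, so both are elementary. By Lemma~\ref{essential}(a), $M_r$ is essential and $H'\cap M_{-r-1}$ is inessential. The latter is open in $M_{-r-1}$, so $M_{-r-1}$ is inessential too.

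Hence there is a least $n$ such that $M=M_n$ is essential. Since $gM_ng\inv=M_{n+h(g)}$ for $g\in H$, minimality gives $H=H^0$.

\emph{Finding the vertex.} From now on all vertices have level $n$; the group $M$ fixes each of them. Put $N_v=\{g\in M:g|_v=1\}$, and let $E$ be the set of $v$ for which $N_v$ is inessential. As $gN_vg\inv=N_{gv}$, the set $E$ is $H$-invariant. We show that it is finite and non-empty.

Choose a compact open subgroup $V$ of $H$ contained in $\hat U$. Since $\pi(MV)=S$, there is a finite set $\Sigma\subseteq M$ such that $\langle V,\Sigma\rangle$ is full. Choose a finite $V$-invariant set $F$ of vertices outside which the elements of $\Sigma$ have their sections in $U$. Then $F$ is invariant under $\langle V,\Sigma\rangle$, and by \eqref{cocycle} every element of this group has its sections outside $F$ in $U$. Let $H''$ be the pointwise stabilizer of $F$ in $\langle V,\Sigma\rangle$. It is full. Put
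\[
N_\infty=H''\cap\bigcap_{v\notin F}N_v .
\]
The group $M\cap H''$ is essential, and $(M\cap H'')/N_\infty$ injects continuously into a power of $U$. By Lemma~\ref{essential}(a), $N_\infty$ is essential. Thus $E\subseteq F$.

The groups $N_\infty$ and $H''\cap N_v$, for $v\in F$, are closed and normal in $H''$. Their intersection lies in the inessential group $M_{n-1}$. By Lemma~\ref{essential}(b), $H''\cap N_v$ is inessential for some $v\in F$. Since $N_v$ is normal in the full subgroup $H_v$, Lemma~\ref{essential}(a) gives $v\in E$.

So $v$ has finite orbit. The kernel of $H_v\to G$ meets the essential group $M$ in the inessential group $N_v$. By Lemma~\ref{essential}(b), this kernel is inessential.
\end{proof}

We return to the notation of \S\ref{sec:K}. Sections of elements of $K_i$ lie in $K_{i+1}\le W$, so we can iterate them. For a vertex $v$ and a finite word $w$ in the vertices, define recursively
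\[
g(vw)=g(v)\,g|_v(w),\qquad g|_{vw}=(g|_v)|_w .
\]
This gives an action of $K$ on words. The identities \eqref{cocycle} hold for words, and $g|_w\in K_{|w|}$ for $g\in K$.

Call a set $Y$ of words \emph{thin} if it is closed under taking prefixes and, whenever $wv,wv'\in Y$, the vertices $v$ and $v'$ have the same level. The group $K$ maps thin sets to thin sets. Put $P_i=\langle U,t,b_i\rangle$. By \eqref{compact} and \eqref{recursion}, $P_i$ has the compact open normal subgroup $\langle U,t\rangle$, so it is elementary.

\begin{lem}\label{thin}
If $g\in K$ and $Y$ is thin, then $g|_w\in P_{|w|}$ for all sufficiently long $w\in Y$.
\end{lem}
\begin{proof}
By \eqref{cocycle}, the elements $g$ that have this property for every thin $Y$ form a subgroup. This subgroup contains $U$, $t$ and $a$, whose sections at non-empty words lie in $U\cup\{t\}$. By \eqref{recursion}, $b_0|_w\in\{1,b_{|w|}\}$ unless $w=o_0^{\,i}o_{m_i}$ for some $i$. A thin set contains at most one such word, since otherwise it would contain both $o_0^{\,i}o_{m_i}$ and $o_0^{\,i}o_0$ for some $i$. So the subgroup also contains $b_0$.
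\end{proof}

\begin{prop}\label{nosub}
For every $m$, the group $K$ has no subquotient in $\sS$.
\end{prop}
\begin{proof}
Suppose that $H\le K$ is closed and $\pi:H\to S\in\sS$ is a continuous surjective homomorphism. We may assume that $H$ is compactly generated. Apply Lemma~\ref{descent} repeatedly, using $K_i\le\hat K_{i+1}$. We obtain words $w_i=v_0\cdots v_{i-1}$ whose stabilizers $H_i$ are open and of finite index in $H$, and such that
\[
\phi_i:H_i\to K_i,\qquad g\mapsto g|_{w_i},
\]
has inessential kernel. The vertex $v_i$ has finite orbit under $\phi_i(H_i)$, so this group preserves levels. It follows that $Y=\bigcup_iHw_i$ is thin.

The group $H$ is generated by $H\cap U$ and finitely many other elements. By Lemma~\ref{thin}, for large $i$ all these generators have sections in $P_i$ at every word of $Hw_i$. By \eqref{cocycle}, so does every element of $H$. Thus $\phi_i(H_i)\le P_i$, and $H_i/\ker\phi_i$ is elementary. By Lemma~\ref{essential}(a), $\ker\phi_i$ is essential, a contradiction.
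\end{proof}

Propositions~\ref{nonelem}, \ref{amenable} and~\ref{nosub} prove Theorem~\ref{A}.

\section{Topologically simple examples}

\begin{prop}\label{simple}
In the tower of \S\ref{sec:rank}, suppose that $G_0$ is transitive on $X(\Lambda_0)$. Then each $G_\alpha$ is transitive on $X(\Lambda_\alpha)$. Moreover $M=\overline{[G_\omega,G_\omega]}$ is topologically simple and has $G_0$ as a subquotient.
\end{prop}
\begin{proof}
The group $G_{\alpha+1}$ contains $G_\alpha[n]$ for every $n$. If $G_\alpha$ is transitive, these subgroups can make the coordinates of a point zero one at a time, from the top. At a limit, $X(\Lambda_\alpha)$ is the union of the earlier sets $X(\Lambda_\beta)$, extended by zero. This proves transitivity. It also shows that $\bigcup_nU_{\Lambda_n}$ is dense in $U_{\Lambda_\omega}$. Hence $\bigcup_n[G_n,G_n]$ is dense in $M$.

The group $G_n$ is supported in $B_n=B_{\Lambda_n}\subseteq X(\Lambda_\omega)$. Let $c_n=t[1]\in G_{n+1}$. The sets $B_n$, $c_nB_n$ and $c_n^2B_n$ are pairwise disjoint. So, for $k,l\in G_n$:
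\begin{itemize}
\item[(1)] the element $[k,c_n]\in M$ agrees with $k$ on $B_n$;
\item[(2)] $[k,l]=[[k,c_n],[l,c_n^2]]\in[M(B_{n+1}),M(B_{n+1})]$.
\end{itemize}
By (1), taking the section at $o_0$ maps the stabilizer of $o_0$ in $M\cap G_1$ onto $G_0$. So $G_0$ is a subquotient of $M$.

Let $N$ be a closed normal subgroup of $M$ and $1\ne g\in N$. For all large $n$, the element $g$ lies in $\langle U_{\Lambda_\omega},G_n\rangle$ and moves some $y\in X(\Lambda_n)$. By Lemma~\ref{extend}, it then moves the set $B=\{x\in B_n:x|_{\Lambda_n}=y\}$ off itself. The inverse of the shift in $G_{n+1}$ maps $B_n$ onto $\{x\in B_n:x|_{\Lambda_n}=0\}$, and an element of $G_n$ maps this set onto $B$. By (1), applied to $G_{n+1}$, some element of $M$ maps $B_n$ onto $B$. Lemma~\ref{higman} now gives $[M(B_n),M(B_n)]\le N$ for all large $n$. By (2), $N=M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
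The groups $G_\alpha$ in the proof of Theorem~\ref{B} are transitive. Start a new tower at $(\Lambda_\alpha,t,D_\alpha)$. By Propositions~\ref{tower} and~\ref{simple}, the resulting group $M$ is amenable, topologically simple and elementary, and has rank greater than $\alpha$.

For the second assertion, start the tower at the amenable group $K$, with $D_0=\langle a,b_0\rangle$. Then $M$ is amenable, topologically simple and non-elementary, provided that $K$ is transitive on $X$.

To check this, note that $a$ and the $b_i$ preserve the size of supports and move leading positions according to an action on $\Lambda$. In this action $a$ adds $1$ to the first entry, while $b_i$ and $a^{-m_i}b_ia^{m_i}$ act on $\{0\}\times\Lambda$ as $b_{i+1}$ and $a$ act on $\Lambda$. By induction on the index of the last non-zero entry, simultaneously for all $i$, the group $\langle a,b_i\rangle$ can move any element of $\Lambda$ to $\mathbf 0$. So any non-zero $x\in X$ can be moved to have leading position $\mathbf 0$, after which a power of $t$ makes its support smaller.
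\end{proof}

\section{A group in $\sS$ that is not abstractly simple}\label{sec:D}

The notation of this section is independent of \S\S\ref{sec:step}--7. We build a group $L\in\sS$ with a continuous action of an infinite procyclic group $Q$, in such a way that a topological generator of $Q$ acts by an inner automorphism.

\paragraph{The compact groups.}
Let $\cA$ be the countable set of balls $x+3^n\Z_3$ in $\Q_3$. The affine group of $\Q_3$ acts faithfully on $\cA$, with open stabilizers. Let $Z$ be the group of translations by $\Z_3$, let $Q$ be the group of multiplications by $1+3\Z_3$, and let $s$ and $d$ be multiplication by $3$ and by $4$. Then:
\begin{itemize}
\item $Q=\overline{\langle d\rangle}$ normalizes $Z$, meets $Z$ trivially and commutes with $s$;
\item $s$ commensurates $Z$, and $\langle Z,s\rangle$ is transitive on $\cA$;
\item $ZQ$ fixes each of the letters $c_j=3^{-j}\Z_3\in\cA$, for $j\ge0$.
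\end{itemize}

Let $T$ be the rooted tree of finite words in $\cA$. A set $wT$ is a \emph{cone}. Put $Y=T\setminus c_0T$. An automorphism $u$ of $T$ has local actions $u_w\in\Sym(\cA)$, defined by $u(wx)=u(w)u_w(x)$. Let $U_0$ be the group of automorphisms with $u_w\in Z$ for $w\in Y$ and $u_w=1$ for $w\notin Y$. Let $Q$ act on every letter of a word, and let $s$ act on the first letter only; these two actions commute. We regard $U_0$ and $Q$ as compact subgroups of $\Sym(Y)$. Then $Q$ normalizes $U_0$ and $Q\cap U_0=1$. Put $U=U_0\rtimes Q$.

\paragraph{Admissible permutations.}
A \emph{cell} with root $w$ is a subset of $Y$ of the form
\[
B=wT\setminus\bigcup_{x\in F}wxT,\qquad F\subseteq\cA\text{ finite}.
\]
The finite disjoint unions of cells form a Boolean algebra, which is preserved by $U$. Distinct points of $Y$ lie in disjoint cells, and every cell contains a cone.

A bijection between cells with roots $w$ and $w'$ is \emph{basic} if it has the form $wz\mapsto w'g(z)$ with $g\in\langle s,d\rangle$. It is a \emph{prefix replacement} if $g=1$. Inverses, compositions and restrictions to subcells of basic maps are basic. A permutation of $Y$ is \emph{admissible} if it is basic on each cell of some finite partition of $Y$. The admissible permutations form a group, which preserves the same Boolean algebra.

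\begin{lem}\label{admissible}
An admissible permutation $f$ centralizes an open subgroup of $Q$, and commensurates both $U_0$ and $U$.
\end{lem}
\begin{proof}
Let $B_1,\dots,B_k$ be a partition into cells on which $f$ is basic. An element of $Q$ that fixes the finitely many letters in the corresponding words $w,w'$ and sets $F$ preserves each $B_i$ and commutes with $f$.

For a cell $B$ as above, $U_0(B)$ consists of the $u\in U_0$ whose local actions outside $B$ are trivial and for which $u_w$ fixes $F$ pointwise. Hence $\prod_iU_0(B_i)$ is open in $U_0$. Suppose that $f$ is given on $B$ by $wz\mapsto w'g(z)$. If $u\in U_0(B)$ and $u_w\in Z\cap g\inv Zg$, then $fuf\inv\in U_0(fB)$, because the other local actions are conjugated only by a power of $d$. So $f$ conjugates an open subgroup of $U_0$ into $U_0$. Together with the first paragraph, this shows that $f$ conjugates an open subgroup of $U$ into $U$. The same applies to $f\inv$.
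\end{proof}

The proof also shows that a prefix replacement $B\to B'$ carries $U_0(B)$ onto $U_0(B')$.

\paragraph{The generators.}
Define injections $\iota_0,\iota_1:Y\to Y$ by
\[
\iota_1(y)=c_1y;\qquad \iota_0(c_1z)=c_1c_0z\quad(z\in T),\qquad \iota_0(y)=y\quad(y\notin c_1T).
\]
They commute with $Q$, and their images $Y_1=c_1T\setminus c_1c_0T$ and $Y_0$ partition $Y$. This is the reason for removing one cone from $T$. For a binary word $\mu$, let $\iota_\mu$ be the corresponding composition, and put $Y_\mu=\iota_\mu(Y)$, so that $Y_\mu=Y_{\mu0}\sqcup Y_{\mu1}$.

Thompson's group $V$ acts on $Y$ by admissible permutations: the element that replaces the binary prefixes $\mu_j$ by $\nu_j$ acts on $Y_{\mu_j}$ as $\iota_{\nu_j}\iota_{\mu_j}\inv$. Recall that $V$ is finitely generated and simple \cite{CFP}. Let $d_\mu$ act as $d$ on $Y_\mu$ and trivially elsewhere. These elements are admissible, and
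\begin{equation}\label{swindle}
d_\mu=d_{\mu0}\,d_{\mu1},\qquad\text{and all $d_\mu$ with $\mu$ non-empty are conjugate under $V$.}
\end{equation}

Finally, define $p:T\to T$ by $p(z)=c_0z$. For each $f\in\{\mathrm{id},s,p\}$, the five injections
\[
\theta_1(z)=c_1c_1f(z),\qquad\theta_j(z)=c_1c_jz\quad(2\le j\le5)
\]
map $T$ onto disjoint cones in $Y_1$. Let $A_f$ be the copy of $\Alt(5)$ that acts by $\gamma(\theta_j(z))=\theta_{\gamma(j)}(z)$ and fixes all other points. Its elements are admissible. Define
\[
L=\langle U_0,\ V,\ d_0,\ A_{\mathrm{id}},\ A_s,\ A_p\rangle,\qquad G=\langle L,Q\rangle .
\]
By Lemma~\ref{admissible}, $(L,U_0)$ and $(G,U)$ are pairs. Both groups are compactly generated and non-discrete. Since $d=d_0d_1\in L$, the subgroup $L$ is dense in $G$.

\begin{lem}\label{compress}
For every cell $B$ there is $g\in L$ with $gY_1\subseteq B$.
\end{lem}
\begin{proof}
Put $C=c_1c_1T$. Composing elements of $A_{\mathrm{id}}$ and $A_s$ gives an element of $L$ that acts on $C$ by $c_1c_1z\mapsto c_1c_1s(z)$. Elements of $U_0$ act on $C$ by applying any element of $Z$ to the first letter of $z$. Since $\langle Z,s\rangle$ is transitive on $\cA$, for each $x\in\cA$ some element of $L$ restricts to the prefix replacement $c_1c_1xT\to c_1c_1c_0T$. Composing elements of $A_p$ and $A_{\mathrm{id}}$ gives the prefix replacement $c_1c_1c_0T\to C$. By induction on word length, every cone in $C$ can be mapped onto $C$ by an element of $L$.

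Each of $Y_0$ and $Y_1$ can be mapped onto $Y_{11}\subseteq C$ by an element of $V$. So there is $v\in V$ such that $vB$ meets $C$, and then $vB\cap C$ contains a cone. Map $Y_1$ into $C$, map $C$ onto this cone, and apply $v\inv$.
\end{proof}

\begin{prop}
The groups $L$ and $G$ are topologically simple.
\end{prop}
\begin{proof}
Let $H$ be $L$ or $G$, let $N$ be a closed normal subgroup of $H$, and let $1\ne g\in N$. Choose $y$ with $gy\ne y$, and disjoint cells $B'\ni y$ and $B''\ni gy$. Then $B'\cap g\inv B''$ contains a cell $B$, and $gB\cap B=\emptyset$. By Lemmas~\ref{higman} and~\ref{compress}, $N$ contains $[H(Y_1),H(Y_1)]$. So $N$ contains the perfect groups $A_f$. It also contains the copy of $V$ supported in $Y_1$, and hence all of $V$.

By \eqref{swindle}, the image of $d_0$ in $H/N$ equals its own square. So $d_0\in N$.

Choose $v\in V$ that agrees with $\iota_1$ on $Y_1$. For $u\in U_0(Y_1)$, the element $v^nuv^{-n}$ lies in $U_0$ and is supported in $c_1^{n+1}T$, so it tends to $1$. It also lies in the closed coset $uN$. Hence $U_0(Y_1)\le N$. Since $Z$ fixes $c_0$ and $c_1$,
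\[
U_0=U_0(Y_1)\times U_0(c_1c_0T)\times U_0(Y\setminus c_1T).
\]
The element of $V$ that exchanges the binary prefixes $0$ and $1$ maps the last two cells into $Y_1$ by prefix replacements. It therefore conjugates the last two factors into the first, and $U_0\le N$. Thus $L\le N$, and $N=H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We have shown that $L,G\in\sS$ and that $L$ is dense in $G$. The group $L$ is generated by $U_0$ and finitely many admissible permutations. By Lemma~\ref{admissible}, an open subgroup $Q'\le Q$ centralizes these permutations, and so normalizes $L$. Since $Q=\langle d\rangle Q'$ and $d\in L$, it follows that $L$ is normal in $G=LQ$. The group $L\cap Q$ is countable, because $[L:U_0]$ is countable and $U_0\cap Q=1$. Therefore
\[
G/L\cong Q/(L\cap Q)
\]
is uncountable and abelian.

The elements $l\in L$ for which $q\mapsto qlq\inv$ is a continuous map $Q\to L$ form a subgroup. It contains $U_0$ and the admissible generators, so it is all of $L$. Since $Q$ acts jointly continuously on the open subgroup $U_0$, it acts jointly continuously on $L$. Thus $Q\to\Aut(L)$ is continuous for the usual (Braconnier) topology. As $\langle d\rangle$ is dense in $Q$, the image lies in the closure of $\Inn(L)$.

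Take $q\in Q\setminus L$. If $q$ induced the same automorphism as some $l\in L$, then $l\inv q$ would be a non-trivial element centralizing the dense subgroup $L$ of $G$. But $G$ has trivial centre. So $\Inn(L)$ is not closed.
\end{proof}

\end{document}
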